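\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{claim}{Claim}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}{Example}

\newcommand{\CSP}{\mathrm{CSP}}
\newcommand{\Pol}{\mathrm{Pol}}
\newcommand{\Opt}{\mathrm{Opt}}
\newcommand{\Inf}{\mathrm{Inf}}
\newcommand{\pr}{\mathrm{pr}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\inst}[1]{\mathcal{#1}}
\newcommand{\vc}[1]{\mathbf{#1}}
\newcommand{\gen}[1]{\langle #1\rangle}
\newcommand{\norm}[1]{\left\| #1 \right\|}
\newcommand{\noise}{\mathsf{N}}

\title{Robust Satisfiability in the Presence of Hard Constraints}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
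Suppose that some constraints of a constraint satisfaction problem are hard and must never be violated, while the others are soft. A robust algorithm has to satisfy all the hard constraints and almost all the soft ones whenever this is possible. Barto and Kozik proved that, without hard constraints, efficient robust algorithms exist exactly for the languages of bounded width. We give the corresponding dichotomy for every finite constraint language and every choice of the relations that may also be imposed as hard constraints. The criterion is algebraic and decidable. One of the three hardness proofs is a reduction from Unique Games.
\end{abstract}

\section{Introduction}

In a constraint satisfaction problem (CSP) we look for values of variables that meet a list of constraints. The problem is usually studied for a fixed \emph{constraint language}, a finite set of relations from which the constraints are drawn. An algorithm is \emph{robust} if, whenever a $(1-\varepsilon)$-fraction of the constraints can be satisfied, it satisfies a $(1-g(\varepsilon))$-fraction, where $g(\varepsilon)$ vanishes with $\varepsilon$. In this definition any constraint may be sacrificed. Many optimization problems are different. A vertex cover has to cover every edge, and the graph left by an odd cycle transversal has to be bipartite. Such problems combine \emph{hard} constraints, which define feasibility, with \emph{soft} ones, which define the objective. This paper determines when the combination has a robust algorithm.

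The study of robust algorithms goes back to Zwick~\cite{Z98}, who gave them for \texttt{2-SAT} and \texttt{Horn-SAT}. Linear equations have none unless P$=$NP, by a theorem of H\aa stad~\cite{H01}. Guruswami and Zhou~\cite{GZ12} conjectured that the dividing line is bounded width, that is, solvability by local consistency. Dalmau and Krokhin~\cite{DK13} proved the necessity of this condition. Its sufficiency was shown for width one in~\cite{DK13,KOTYZ} and in general by Barto and Kozik~\cite{BK16}. Later work has addressed the rate of $g$~\cite{DKKMMO,DKM18}, promise problems~\cite{BGS23,BCGPZ26} and relations of unbounded arity~\cite{BEM26}.

Hard constraints change the picture. Guruswami and Lee~\cite{GL16} showed that both of Zwick's examples lose their robust algorithms once clauses can be declared hard; for \texttt{2-SAT} this uses the Unique Games Conjecture (UGC) of Khot~\cite{K02}. Under the UGC, odd cycle transversal has no robust algorithm either, as follows from the work of Bansal and Khot~\cite{BanK09}, although its edge version has one. Vertex cover and minimum $s$--$t$ cut with undeletable edges remain robustly solvable. For unary soft constraints, the related question of constant-factor approximation has been answered for several classes of languages~\cite{DHL25,KZ26}. We are not aware of an earlier classification of robust solvability with hard constraints over arbitrary finite domains. The algorithm of~\cite{BK16} does not provide one, since it works by discarding constraints.

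We classify all pairs $\Delta\subseteq\Gamma$, where $\Gamma$ is the language of the soft constraints and $\Delta$ that of the hard ones. After the usual passage to a core, a robust algorithm exists if $\Gamma$ has bounded width, $\Delta$ has a near unanimity polymorphism, and $\Gamma$ has polymorphisms of all arities that are symmetric \emph{within the connected components} of the relations definable from $\Delta$. The error is then $O(1/\log(1/\varepsilon))$, which under the UGC is optimal already for \texttt{Horn-3-SAT} without hard constraints~\cite{GZ12}. If one of the conditions fails, then almost satisfiable instances are NP-hard to distinguish from instances that are a constant away from satisfiable. For the third condition this assumes the UGC, a proof of which has recently been announced~\cite{OAI26}.

The algorithm rests on a local form of the bounded width theorem. We show that an SDP solution can be rounded by a finite table, one variable at a time. The table sees only how the subsets of the domain are ordered by their weights and by their projections on one Gaussian vector. The third condition is what allows us to modify the table so that no hard constraint has to be discarded.

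\section{Preliminaries}

\subsection{CSP with hard constraints and robust algorithms}

A \emph{constraint language} is a finite set of nonempty relations on a finite set $D$. A \emph{constraint} consists of a tuple of variables, its \emph{scope}, and a relation of the same arity. An assignment of elements of $D$ to the variables \emph{satisfies} it if it maps the scope into the relation. We write $[n]=\{1,\dots,n\}$.

\begin{definition}
Let $\Delta\subseteq\Gamma$ be constraint languages. An \emph{instance} $\inst I$ of $\CSP(\Gamma,\Delta)$ consists of a finite set $V$ of variables, \emph{hard} constraints with relations from $\Delta$, and \emph{soft} constraints with relations from $\Gamma$. The soft constraints have positive rational weights with sum $1$. An assignment is \emph{feasible} if it satisfies every hard constraint. Its \emph{value} is the weight of the soft constraints it satisfies, and its \emph{loss} is one minus its value. We consider only instances with a feasible assignment, and $\Opt(\inst I)$ is the largest value of such an assignment.
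\end{definition}

\begin{definition}
The problem $\CSP(\Gamma,\Delta)$ is \emph{robustly solvable} with error function $g$, where $\lim_{\varepsilon\to0}g(\varepsilon)=0$, if a randomized polynomial-time algorithm always outputs a feasible assignment, of expected value at least $1-g(\varepsilon)$ whenever $\Opt(\inst I)\ge1-\varepsilon$.

The problem has a \emph{hard gap} if there is $c>0$ such that, for every $\varepsilon\in(0,c)$, it is NP-hard to distinguish $\Opt(\inst I)\ge1-\varepsilon$ from $\Opt(\inst I)\le1-c$.
\end{definition}

A problem with a hard gap is not robustly solvable unless NP$=$RP. The assumption $\Delta\subseteq\Gamma$ is no restriction if $\Gamma$ contains equality. In that case a soft constraint with a relation from $\Delta$ is simulated by a hard constraint on fresh variables, tied to the original ones by soft equalities.

\subsection{Primitive positive definitions, polymorphisms}

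A relation is \emph{pp-definable} from a language if it can be defined using the relations of the language, equality, conjunction and existential quantification. We call a nonempty relation \emph{hard-definable} if it is pp-definable from $\Delta$. Operations on $D$ are applied to tuples coordinatewise. An operation is a \emph{polymorphism} of $\Gamma$ if every relation in $\Gamma$ is closed under it, and $\Pol(\Gamma)$ is the set of polymorphisms. For $Q\subseteq D^r$ we denote by $\gen Q$ the closure of $Q$ under $\Pol(\Gamma)$. A relation is \emph{irredundant} if no two coordinates agree in all its tuples.

\begin{theorem}[\cite{G68,BKKR69}, see \cite{BK16}]\label{thm:galois}
A nonempty relation is pp-definable from $\Gamma$ if and only if it is closed under $\Pol(\Gamma)$. If it is also irredundant, then it has a pp-definition without equality.
\end{theorem}

In particular, hard-definable relations are closed under $\Pol(\Delta)\supseteq\Pol(\Gamma)$.

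An operation of arity at least $3$ is a \emph{near unanimity} operation if it returns $a$ whenever all its arguments, with at most one exception, are $a$. A relation is \emph{$K$-decomposable} if it contains every tuple whose projections to at most $K$ coordinates lie in the corresponding projections of the relation.

\begin{theorem}[\cite{BP75,Mi78,JCC98}]\label{thm:nu}
For $K\ge2$, the language $\Delta$ has a $(K+1)$-ary near unanimity polymorphism if and only if all hard-definable relations are $K$-decomposable. In this case one can decide in polynomial time whether a partial assignment extends to a feasible one, and find an extension. Every algebra with a near unanimity operation has a distributive congruence lattice.
\end{theorem}

\subsection{Cores and bounded width}

The language $\Gamma$ is a \emph{core} if each of its unary polymorphisms is a permutation. If $e\in\Pol(\Gamma)$ is unary with a smallest possible image, then replacing every relation $R$ of $\Gamma$ and $\Delta$ by $e(R)$ turns $\Gamma$ into a core on $e(D)$ and does not change the optimum of any instance. \emph{From now on $\Gamma$ is a core.} We also assume $|D|\ge2$, the other case being trivial.

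A language has \emph{bounded width} if satisfiability of its instances is decided by a local consistency algorithm. Solutions of satisfiable instances can then be found in polynomial time. We refer to~\cite{BK14,BK16} for the definition and use the following description.

\begin{theorem}[\cite{BK14,JMMM16}]\label{thm:wnu}
If a core has bounded width, then it has a binary polymorphism $\ast$ and polymorphisms $w_n$ of all arities $n\ge3$ such that $a\ast a=a$ and $w_n(a,\dots,a,b,a,\dots,a)=a\ast b$ for all $a,b$ and every position of $b$. Conversely, every language with such polymorphisms has bounded width.
\end{theorem}

\section{The characterization and first reductions}

\subsection{Symmetry within components}

Split the coordinates of a relation $R$ into two nonempty groups, and let $X$ and $Y$ be the projections of $R$ to these groups. Then $R\subseteq X\times Y$ is a bipartite graph. We say that $a\in X$ and $b\in Y$ are \emph{linked} in $R$ if they lie in the same connected component.

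\begin{definition}\label{def:sym}
An \emph{$n$-ary test} consists of a hard-definable relation $R\subseteq X\times Y$, pairs $(a_1,b_1),\dots,(a_n,b_n)\in R$, and a permutation $\pi$ of $[n]$ such that $a_k$ and $b_{\pi(k)}$ are linked in $R$ for every $k$. An $n$-ary operation $t$ \emph{passes} the test if
\[
\bigl(t(a_1,\dots,a_n),\ t(b_{\pi(1)},\dots,b_{\pi(n)})\bigr)\in R .
\]
It is \emph{$\Delta$-symmetric} if it passes all $n$-ary tests.
\end{definition}

The \emph{rows of the test} are the rows $x_1,\dots,x_r\in D^n$ of the matrix with columns $(a_k,b_{\pi(k)})$, where $r$ is the arity of $R$. So $t$ passes if $(t(x_1),\dots,t(x_r))\in R$. We will use the following observation, valid for all coordinates $i,j$ and all $A,B\subseteq D$:
\begin{equation}\label{eq:rows}
\text{if $q_i\in A\Leftrightarrow q_j\in B$ for all $q\in R$, then } \{k: x_i(k)\in A\}=\{k:x_j(k)\in B\}.
\end{equation}
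This is clear if $i$ and $j$ are in the same group. Otherwise the two conditions define a function on the vertices of the bipartite graph that is constant on components.

\subsection{The main theorem}

\begin{theorem}\label{thm:main}
Let $\Delta\subseteq\Gamma$ be constraint languages, where $\Gamma$ is a core. Consider the following conditions.
\begin{itemize}
\item[(a)] $\Gamma$ has bounded width.
\item[(b)] $\Delta$ has a near unanimity polymorphism.
\item[(c)] $\Gamma$ has $\Delta$-symmetric polymorphisms of all arities.
\end{itemize}
If all three hold, then $\CSP(\Gamma,\Delta)$ is robustly solvable with error $O(1/\log(1/\varepsilon))$. If (a) or (b) fails, then it has a hard gap. If (c) fails, then it has a hard gap assuming the UGC. It is decidable whether a given pair $(\Gamma,\Delta)$ satisfies all three conditions.
\end{theorem}

\begin{example}
If $\Delta=\emptyset$, then hard-definable relations are conjunctions of equalities. Their components are complete bipartite graphs, so (b) and (c) are trivial, and we recover the characterization of~\cite{BK16}. Condition (c) also holds whenever $\Gamma$ has symmetric polymorphisms of all arities, as Horn languages do.
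\end{example}

\begin{example}
Let $\Gamma$ be \texttt{2-SAT} and let $\Delta=\{\le\}$. Then (a) and (b) hold. The graph of $\le$ is connected, and the tests built from $(0,0)$ and $(1,1)$ force $t(0,1)=t(1,0)$. Such a $t$ does not preserve $\ne$, so (c) fails.

For odd cycle transversal let $D=\{0,1,\bot\}$, $R=D^2\setminus\{(0,0),(1,1)\}$, $\Delta=\{R\}$ and $\Gamma=\{R,\{0,1\}\}$. The test built from $(0,1)$ and $(1,0)$ forces $t(0,1)=\bot$, so (c) fails again.
\end{example}

\begin{example}
Let $D=\{0,1\}^2$. Let $\Gamma=\Delta$ consist of the nonempty relations of arity at most two that impose an affine relation on the first bits and a Horn relation on the second bits. Here (a) and (b) hold thanks to the majority operation. There is no commutative binary polymorphism, and projections of arity at least two are not $\Delta$-symmetric. Still (c) holds: take the first bit of the first argument and the minimum of all the second bits.
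\end{example}

\subsection{The first two obstacles}

If (a) fails, then there is a hard gap even without hard constraints, by the reduction of Dalmau and Krokhin~\cite{DK13} from H\aa stad's theorem. For (b) we reduce from hypergraph vertex cover, as is done for constant-factor approximation in~\cite{DKM18,DHL25}.

\begin{proposition}\label{prop:nu}
If (a) holds and (b) fails, then $\CSP(\Gamma,\Delta)$ has a hard gap.
\end{proposition}

\begin{proof}
Fix $k\ge3$. Given a $k$-uniform hypergraph with vertex weights of sum $1$, it is NP-hard to tell whether it has a vertex cover of weight at most $2/k$ or none of weight less than $1/2$~\cite{DGKR05}.

By Theorem~\ref{thm:nu} some hard-definable relation is not $3k|D|^2$-decomposable. Take a tuple witnessing this and project to a minimal set of coordinates on which it is still outside the relation. We get a hard-definable $R$ of arity greater than $3k|D|^2$ and a tuple outside $R$ that can be moved into $R$ by changing any one coordinate suitably. By the pigeonhole principle, after reordering coordinates the tuple is $(a,\dots,a,d_1,\dots,d_l)$, it starts with $3k$ copies of $a$, and changing any one of these copies to the same element $b$ moves it into $R$. For $I\subseteq[3k]$ with $|I|\ge3$, apply $w_{|I|}$ from Theorem~\ref{thm:wnu} to the changed tuples indexed by $I$. This shows that changing all the copies in $I$ to $a\ast b$ also gives a tuple of $R$.

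Our instance has a variable $c_d$ for every $d\in D$ and a variable for every vertex. For an edge $\{v_1,\dots,v_k\}$ we impose
\[
R(v_1,v_1,v_1,\dots,v_k,v_k,v_k,c_{d_1},\dots,c_{d_l})
\]
by hard constraints and auxiliary variables; equalities in the pp-definition are handled by identifying variables. Let $m$ be the number of pairs $(S,q)$ with $q\in S\in\Gamma$. Half of the soft weight is spread evenly over the $m$ constraints $S(c_{q_1},c_{q_2},\dots)$. The other half is divided among the vertices according to their weights. The share of $v$ is spread evenly over the same $m$ constraints with every occurrence of $c_a$ replaced by $v$.

Given a cover of weight at most $2/k$, set $c_d=d$, give the value $a\ast b$ to the cover, and give $a$ to the other vertices. This extends to a feasible assignment with loss at most $1/k$.

Conversely, take a feasible assignment with loss less than $1/(4m)$. The values of the $c_d$ define a unary polymorphism of $\Gamma$. It is a permutation, and after composing with its inverse we may assume $c_d=d$. The vertices with value different from $a$ form a cover. Each of them violates one of its $m$ constraints, since otherwise $\Gamma$ would have a non-injective unary polymorphism. So this cover has weight less than $1/2$. As $m$ does not depend on $k$, we have a hard gap.
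\end{proof}

\subsection{An overview of the proof}

Section~\ref{sec:schemes} constructs the rounding table. An SDP solution gives each set of values of a variable a \emph{level}, which is roughly its weight, and a \emph{color}, which is the projection of its vector on a Gaussian. Once negligible tuples are dropped from a constraint, two sets belonging to different variables may become equivalent. Bounded width yields a table that satisfies the constraint if all such pairs have equal colors. For a soft constraint the colors are close enough with high probability. For hard constraints, which must all hold at once, we can count only on the equivalences that are valid in the whole relation. We use $\Delta$-symmetric polymorphisms to remove the dependence on the remaining equivalences, one at a time.

Section~\ref{sec:alg} applies the table to almost all variables and uses near unanimity to fill in the rest. Section~\ref{sec:hard} proves that (c) is necessary.

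\section{Prague instances and rounding schemes}\label{sec:schemes}

Throughout this section $\Gamma$ has bounded width.

\subsection{Weak Prague instances}

Consider an ordinary CSP instance with binary constraints $P_{x,y}$ on pairs of distinct variables, at most one per pair, where $P_{y,x}$ is the inverse of $P_{x,y}$. A \emph{pattern} is a walk along constrained pairs. For a set $A$ and a pattern $p$, let $A+p$ be the image of $A$ under the composition of the relations along $p$, and let $A-p$ be the image under the reversed walk. The instance is a \emph{weak Prague instance} if every variable occurs in a constraint and the following hold.
\begin{itemize}
\item[(P1)] There are nonempty sets $P_x$ such that each $P_{x,y}$ projects onto $P_x$ and $P_y$.
\item[(P2)] If $A\subseteq P_x$, $p$ is a pattern from $x$ to $x$, and $A+p=A$, then $A-p=A$.
\item[(P3)] If $A\subseteq P_x$, $p_1,p_2$ are patterns from $x$ to $x$, and $A+p_1+p_2=A$, then $A+p_1=A$.
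\end{itemize}

\begin{theorem}[{\cite{BK14}, \cite[Section 5]{BK16}}]\label{thm:prague}
A weak Prague instance over a language of bounded width has a solution. Closing all relations of a weak Prague instance under the operations of a clone gives a weak Prague instance.
\end{theorem}

\subsection{Rounding schemes}

\begin{definition}
A \emph{profile} is a triple $(P,\ell,c)$, where $\emptyset\ne P\subseteq D$, the \emph{level} function $\ell:2^P\to\mathbb R$ is strictly increasing under inclusion, and the \emph{color} function $c:2^P\to\mathbb R$ is injective. Two profiles are \emph{similar} if they have the same $P$, their levels induce the same preorder on $2^P$, and their colors induce the same order on $2^P$. A \emph{rounding scheme} is a map from profiles to $D$ that is constant on similarity classes.
\end{definition}

There are only finitely many rounding schemes. For $Q\subseteq D^r$ and $A\subseteq D$ we call $Q[i,A]=\{q\in Q:q_i\in A\}$ a \emph{cylinder}.

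\begin{definition}
A \emph{configuration over} a nonempty $Q\subseteq D^r$ is a tuple of profiles $(P_i,\ell_i,c_i)_{i\in[r]}$ such that $P_i=\pr_iQ$ and, for all $i,j$, $A\subseteq P_i$ and $B\subseteq P_j$,
\[
Q[i,A]\subseteq Q[j,B]\ \Longrightarrow\ \ell_i(A)\le\ell_j(B),
\]
with strict inequality if the inclusion is strict. The \emph{output} of a scheme $h$ is the tuple $(h(P_i,\ell_i,c_i))_{i\in[r]}$.

The pairs $(i,A)$ with $A\subseteq P_i$ are the \emph{items} of the configuration, and $c_i(A)$ is the color of $(i,A)$. Items $(i,A)$ and $(j,B)$ are \emph{twins} if $Q[i,A]=Q[j,B]$. For a relation $R\supseteq Q$, they are \emph{$R$-bonded} if there are $\tilde A,\tilde B\subseteq D$ with
\[
A=\tilde A\cap P_i,\qquad B=\tilde B\cap P_j,\qquad R[i,\tilde A]=R[j,\tilde B].
\]
The configuration is \emph{coherent} if twins have equal colors, and \emph{$R$-coherent} if $R$-bonded items have equal colors.
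\end{definition}

Bonded items are twins, and twins have equal levels. A class of twins contains at most one item of each coordinate.

\begin{definition}
A scheme is \emph{sound} if its output on every coherent configuration over any $Q$ lies in $\gen Q$. It is \emph{$\Delta$-sound} if, in addition, for every hard-definable $R$, its output on every $R$-coherent configuration over any $Q\subseteq R$ lies in $R$.
\end{definition}

By repeating coordinates we see that a scheme which meets one of these requirements in arity $r$ meets it in all smaller arities. As there are finitely many schemes, it is enough to construct a scheme for each $r$ separately.

Barto and Kozik obtain (P2) and (P3) from the fact that an SDP vector either grows or stays the same along a step~\cite[Section 5.2]{BK16}; see also Brady's notes~\cite{Br22}. We apply this argument to an instance that contains all rankings of subsets at once, and then use Ramsey's theorem. Extracting operations from a large consistent instance by a Ramsey argument is an idea used in~\cite{JMMM16}.

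\begin{theorem}\label{thm:sound}
There is a sound rounding scheme.
\end{theorem}

\begin{proof}
Fix $r$ and a large $N$. A \emph{ranking} of a set $X$ is an injective map $\rho:2^X\to[N]$ that increases under inclusion. We define an instance $\inst J$ with two disjoint kinds of variables. The \emph{small} ones are the pairs $(P,\rho)$ with $\emptyset\neq P\subseteq D$, and the \emph{large} ones are the pairs $(Q,\rho)$ with $\emptyset\neq Q\subseteq D^r$. In both cases $\rho$ is a ranking of the set. For every large variable $(Q,\rho)$ and every $i\in[r]$, put $\rho_i(A)=\rho(Q[i,A])$ and join $(Q,\rho)$ to the small variable $(\pr_iQ,\rho_i)$ by the relation $\{(q,q_i):q\in Q\}$.

If $i$ and $j$ give the same small variable, then they give the same relation, because $\rho$ is injective. A small variable $(P,\rho)$ is joined to the large variable formed by the diagonal of $P^r$. To have a single domain we identify $D$ with the diagonal of $D^r$. Condition (P1) is clear.

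A step from a small variable sends $A$ to $Q[i,A]$. It keeps the rank, and the reverse step undoes it. A step from a large variable sends $E\subseteq Q$ to $\pr_iE$, whose rank is $\rho(Q[i,\pr_iE])\ge\rho(E)$. Equality holds only if $Q[i,\pr_iE]=E$, that is, only if the reverse step undoes it. Hence, if $A+p=A$ for a closed pattern $p$, then the rank is constant along $p$ and every step is undone by its reverse. This gives (P2). It also gives (P3), since rankings are injective.

Close the relations of $\inst J$ under $\Pol(\Gamma)$, acting coordinatewise. The resulting language has bounded width by Theorem~\ref{thm:wnu}, so the resulting instance has a solution $s$ by Theorem~\ref{thm:prague}. For every large variable we have
\begin{equation}\label{eq:sol}
\bigl(s(\pr_iQ,\rho_i)\bigr)_{i\in[r]}\in\gen Q .
\end{equation}
A ranking is determined by its image and by the order it induces. So, if $N$ is large enough, Ramsey's theorem gives $Z\subseteq[N]$ of size $2^{|D|^r}$ such that, for small variables with ranks in $Z$, the value $s(P,\rho)$ depends only on $P$ and the induced order on $2^P$. Let $h(P,\ell,c)$ be this value for the lexicographic order by $(\ell,c)$.

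Take a coherent configuration over $Q\subseteq D^r$. Give the cylinder $Q[i,A]$, where $A\subseteq P_i$, the key $(\ell_i(A),c_i(A))$. This is well defined, and keys increase lexicographically under inclusion. Give an arbitrary $E\subseteq Q$ the largest key of a cylinder contained in it. Order $2^Q$ by key, then by cardinality, then arbitrarily, and let $\rho$ be a ranking with values in $Z$ that induces this order. Each $\rho_i$ induces the lexicographic order by $(\ell_i,c_i)$. By~\eqref{eq:sol}, the output of $h$ is in $\gen Q$.
\end{proof}

A scheme yields operations as follows. The \emph{profile of a word} $x:[n]\to D$ is given by
\[
P=x([n]),\qquad \ell(A)=|x^{-1}(A)|,\qquad c(A)=\sum_{k\in x^{-1}(A)}2^k .
\]
Let $h^{(n)}(x)$ be the value of $h$ on this profile. The profiles of the rows of a matrix form a coherent configuration over the set of its columns. Therefore $h^{(n)}\in\Pol(\Gamma)$ if $h$ is sound.

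\subsection{Schemes that respect hard constraints}

We need two lemmas about connected components.

\begin{lemma}\label{lem:pair}
Take an $R$-coherent configuration over $Q\subseteq R$ and two coordinates $i\neq j$. Let $\Lambda$ be the set of pairs linked in $\pr_{ij}R$. Then the profiles with indices $i$ and $j$ form a coherent configuration over $Q'=\Lambda\cap(P_i\times P_j)$.
\end{lemma}

\begin{proof}
Since $Q'\supseteq\pr_{ij}Q$, the projections of $Q'$ are $P_i$ and $P_j$. Inclusions between cylinders of the same coordinate cause no problem, so by symmetry it suffices to consider $Q'[1,A]\subseteq Q'[2,B]$, where $A\subseteq P_i$ and $B\subseteq P_j$. Let $A'$ and $B'$ be the traces on $P_i$ and $P_j$ of the union of the components of $\pr_{ij}R$ that meet $A$. Then $A\subseteq A'$, $B'\subseteq B$, and the items $(i,A')$, $(j,B')$ are $R$-bonded. Thus
\[
Q'[1,A]\subseteq Q'[1,A']=Q'[2,B']\subseteq Q'[2,B],\qquad \ell_i(A)\le\ell_i(A')=\ell_j(B')\le\ell_j(B).
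\]
If $A=A'$ and $B=B'$, then the cylinders, the levels and the colors are all equal. Otherwise both the inclusion and the inequality are strict.
\end{proof}

\begin{lemma}\label{lem:cd}
Assume (b). Let $R$ be hard-definable with coordinates split into nonempty groups $I$ and $J$, and let $a\in\pr_IR$, $b\in\pr_JR$. If $a_i$ and $b_j$ are linked in $\pr_{ij}R$ for all $i\in I$ and $j\in J$, then $a$ and $b$ are linked in $R$.
\end{lemma}

\begin{proof}
View $R$ as an algebra with a near unanimity operation, and let $\eta_i$ be the kernel of the $i$th projection. Choose $q,q'\in R$ extending $a$ and $b$, respectively. The hypothesis says that $(q,q')\in\eta_i\vee\eta_j$ for all $i\in I$, $j\in J$. By distributivity, $(q,q')\in(\bigwedge_{i\in I}\eta_i)\vee(\bigwedge_{j\in J}\eta_j)$. So the edges $q$ and $q'$ lie in the same component.
\end{proof}

\begin{theorem}\label{thm:scheme}
Assume (a) and (b). Then (c) holds if and only if there is a $\Delta$-sound rounding scheme.
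\end{theorem}

\begin{proof}
Let $h$ be $\Delta$-sound, take a test, and let $Q=\{(a_k,b_k):k\in[n]\}$. Permuting a word changes only the colors in its profile. So the profiles of the rows of the test form a configuration over $Q$, which is $R$-coherent by~\eqref{eq:rows}. Hence $h^{(n)}$ passes the test, and (c) holds.

Now assume (c). Fix $r$ and a large $N$, and consider for the moment only profiles with colors in $[N]$. Call a configuration \emph{clean} if items of equal color are always twins. Its \emph{defect} is then the number of colors used minus the number of twin classes. For $d=0,1,\dots$ we construct a map $h_d$ from such profiles to $D$. It depends on the levels only through their preorder, but it may depend on the actual colors. It has two properties.
\begin{itemize}
\item[(i)] Its output on a coherent configuration over any $Q$ lies in $\gen Q$.
\item[(ii)] If $R\subseteq D^r$ is hard-definable, then its output on a clean $R$-coherent configuration of defect at most $d$ lies in $R$.
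\end{itemize}
A clean configuration of defect $0$ is coherent, so the scheme from Theorem~\ref{thm:sound} serves as $h_0$. Let $t\in\Pol(\Gamma)$ be $\Delta$-symmetric, with arguments indexed by the symmetric group $S_N$, and put
\[
h_{d+1}(P,\ell,c)=t\bigl((h_d(P,\ell,\sigma\circ c))_{\sigma\in S_N}\bigr).
\]
Applying one permutation to all colors preserves coherence, $R$-coherence, cleanness and the defect. Since $t$ preserves $\gen Q$ and $R$, the map $h_{d+1}$ inherits (i), and it inherits (ii) for defect at most $d$.

Consider a clean $R$-coherent configuration of defect $d+1$. Some two twins have different colors $\alpha$ and $\beta$. Let $J$ be the set of coordinates that use $\beta$, and let $I$ be its complement. All items colored $\alpha$ or $\beta$ are in one twin class, so no coordinate in $J$ uses $\alpha$. In particular $I\neq\emptyset$. Let $\kappa\in S_N$ be the transposition of $\alpha$ and $\beta$. Applying $\kappa$ to the colors in the coordinates from $J$ simply renames $\beta$ to $\alpha$ everywhere. The result is clean, $R$-coherent, and of defect $d$. So for every $\sigma\in S_N$ the tuples
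\[
a_\sigma=\bigl(h_d(P_i,\ell_i,\sigma\circ c_i)\bigr)_{i\in I},\qquad
b_\sigma=\bigl(h_d(P_j,\ell_j,\sigma\circ\kappa\circ c_j)\bigr)_{j\in J}
\]
satisfy $(a_\sigma,b_\sigma)\in R$.

The pair $(a_\sigma,b_{\sigma\kappa})$ is the output of $h_d$ on the original configuration recolored by $\sigma$. For $i\in I$ and $j\in J$, the relation $\Lambda$ of Lemma~\ref{lem:pair} is pp-definable from $R$ and hence closed under $\Pol(\Gamma)$. By that lemma and (i), the coordinates $i$ and $j$ of this output are linked in $\pr_{ij}R$. By Lemma~\ref{lem:cd}, $a_\sigma$ and $b_{\sigma\kappa}$ are linked in $R$. Therefore the pairs $(a_\sigma,b_\sigma)$ and the permutation $\sigma\mapsto\sigma\kappa$ form a test. That $t$ passes it means that the output of $h_{d+1}$ on the original configuration is in $R$. This completes the induction.

A configuration of arity $r$ has at most $d=r2^{|D|}$ items, so its defect is at most $d$. If $N$ was chosen large enough in terms of $r$ and $|D|$, then Ramsey's theorem gives $Z\subseteq[N]$ of size $d$ such that, on profiles with colors in $Z$, the map $h_d$ depends only on the similarity class. This defines a scheme $h$.

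The real colors of any configuration of arity $r$ can be moved into $Z$ by an increasing map, so $h$ is sound in arity $r$. In an $R$-coherent configuration, first perturb the colors slightly so that each class of the equivalence generated by bonding has its own color. These classes consist of twins. So the configuration becomes clean and stays $R$-coherent, and its profiles stay in their similarity classes. After moving the colors into $Z$, property (ii) shows that the output is in $R$.
\end{proof}

\subsection{Decidability}

Condition (a) is decidable~\cite{BK14}, and so is (b) by a theorem of Barto~\cite{B13}. If both hold, find $K\geq2$ that bounds the arities in $\Gamma$ and such that $\Delta$ has a $(K+1)$-ary near unanimity polymorphism. We claim that (c) holds if and only if some scheme meets the two requirements of $\Delta$-soundness in arities at most $K$.

One direction is contained in Theorem~\ref{thm:scheme}. Conversely, for such a scheme $h$ we have $h^{(n)}\in\Pol(\Gamma)$. The restriction of an $R$-coherent configuration to a set $I$ of coordinates is $\pr_IR$-coherent. So by $K$-decomposability the second requirement holds in all arities, and $h^{(n)}$ passes all tests as above.

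The hard-definable relations of arity at most $K$ can be listed, and a configuration matters only up to the order type of its levels and of its colors. Hence (c) can be checked by a finite search.

\section{Robust algorithm with hard constraints}\label{sec:alg}

We now prove the algorithmic part of Theorem~\ref{thm:main}.

\begin{theorem}\label{thm:alg}
If (a), (b) and (c) hold, then $\CSP(\Gamma,\Delta)$ is robustly solvable with error $O(1/\log(1/\varepsilon))$.
\end{theorem}

Fix a $\Delta$-sound scheme $h$ and a number $K$ as in the previous subsection. Put
\[
H=|D|^K+1,\qquad W=4^{|D|^K},\qquad M=H^{W+1}.
\]
Note that $\sqrt M>6K$.

\subsection{The relaxation and the rounding}

Let $\inst I$ be an instance with $\Opt(\inst I)=1-\varepsilon$. If $\varepsilon=0$, we find a solution using bounded width. So assume that $\varepsilon$ is at least the smallest weight $w_{\min}$.

For every $\bar x=(x_1,\dots,x_K)\in V^K$ compute the set $R_{\bar x}\subseteq D^K$ of values that $\bar x$ takes in feasible assignments. This takes polynomial time by Theorem~\ref{thm:nu}, and $R_{\bar x}$ is hard-definable. The SDP asks for vectors $\vc x_a$, where $x\in V$ and $a\in D$, and probability distributions $\lambda_{\bar x}$ supported in $R_{\bar x}$, such that
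\[
\vc x_a\cdot\vc y_b=\lambda_{\bar x}\{q:q_i=a,\ q_j=b\}\qquad\text{whenever $x=x_i$ and $y=x_j$.}
\]
For a soft constraint $C$, extend its scope to a tuple $\bar x(C)\in V^K$ by repeating a variable. Let $e_C$ be the probability that a tuple drawn from $\lambda_{\bar x(C)}$ violates $C$. The SDP minimizes the weighted sum of the $e_C$, and its optimum is at most $\varepsilon$. We first assume that it is solved exactly and return to precision at the end.

Write $\vc x_A=\sum_{a\in A}\vc x_a$, and let $\mu_x$ be the common marginal distribution of $x$. If $x=x_i$ and $y=x_j$, then
\begin{equation}\label{eq:dist}
\norm{\vc x_A-\vc y_B}^2=\lambda_{\bar x}\{q:\text{exactly one of $q_i\in A$, $q_j\in B$ holds}\}.
\end{equation}
Let $\delta\le\varepsilon$ be the maximum of the SDP optimum and $w_{\min}$. We may assume $\delta\le(2|D|)^{-4}$, since otherwise any feasible assignment meets the required bound.

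\begin{itemize}
\item[1.] Choose $\theta\in[\delta^{1/2},\delta^{1/4}]$ with $\log\theta$ uniformly distributed, and an independent standard Gaussian vector $\vc g$. Call a vector $\vc u$ \emph{decided} if the numbers $\norm{\vc u}^2$ and $(\vc g\cdot\vc u)^2$ are both at most $\theta$ or both at least $M\theta$.
\item[2.] Call a variable $x$ \emph{good} if, for all $A,B\subseteq D$, the vector $\vc x_A-\vc x_B$ is decided and $|\mu_x(A)-\mu_x(B)|\notin(\theta,M\theta)$.
\item[3.] For a good $x$ put $P_x=\{a:\mu_x(a)>\theta\}$ and, for $A\subseteq P_x$,
\[
\ell_x(A)=\min\{\mu_x(B):B\subseteq P_x,\ |\mu_x(A)-\mu_x(B)|\le\theta\},\qquad c_x(A)=\vc g\cdot\vc x_A .
\]
Assign to $x$ the value $h(P_x,\ell_x,c_x)$.
\item[4.] Extend this partial assignment to a feasible one.
\end{itemize}

Let $x$ be good. Then $P_x\ne\emptyset$, and $\ell_x(A)<\ell_x(B)$ holds exactly if $\mu_x(B)-\mu_x(A)>\theta$. For distinct $A,B\subseteq P_x$ we have $\norm{\vc x_A-\vc x_B}^2>\theta$, while for $A\subseteq D\setminus P_x$ we have $\norm{\vc x_A}^2\le|D|\theta<M\theta$. These vectors are decided, so
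\begin{align}
|c_x(A)-c_x(B)|&>6K\sqrt\theta&&\text{for distinct }A,B\subseteq P_x,\label{eq:far}\\
|\vc g\cdot\vc x_A|&\le\sqrt\theta&&\text{for }A\subseteq D\setminus P_x.\label{eq:tiny}
\end{align}
In particular, $(P_x,\ell_x,c_x)$ is a profile.

\subsection{Proof of Theorem~\ref{thm:alg}}

Call a soft constraint $C$ \emph{good} if $e_C\le\theta$, its variables are good, and $\vc x_A-\vc y_B$ is decided for all $x,y$ in its scope and all $A,B\subseteq D$.

\begin{claim}\label{cl:good}
The expected weight of soft constraints that are not good is $O(1/\log(1/\varepsilon))$.
\end{claim}

\begin{proof}
By Markov's inequality the constraints with $e_C>\theta$ have weight at most $\delta^{1/2}$. The number $\log\theta$ is uniform in an interval of length $\frac14\log(1/\delta)$. A fixed number lies in $(\theta,M\theta)$ only if $\log\theta$ lies in a certain interval of length $\log M$. For $\vc u\ne0$ write $\vc g\cdot\vc u=Z\norm{\vc u}$, where $Z$ is standard normal. Given $Z$, the vector $\vc u$ is undecided only if $\log\theta$ lies in a certain interval of length $\log M+|\log Z^2|$, and $\E|\log Z^2|$ is finite. Each constraint involves a bounded number of such events.
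\end{proof}

The next claim holds for \emph{every} tuple of good variables. This is why no hard constraint has to be discarded.

\begin{claim}\label{cl:conf}
Let $\bar x\in V^K$ consist of good variables and let $\lambda=\lambda_{\bar x}$. There are $\theta'\in[\theta,M\theta/H]$ and a configuration over $Q=\{q:\lambda(q)>\theta'\}$ such that $\lambda(D^K\setminus Q)\le\theta'$ and the $i$th profile is similar to that of $x_i$ and has the same colors.
\end{claim}

\begin{proof}
There are at most $W$ numbers $|\lambda(E)-\lambda(E')|$ with $E,E'\subseteq D^K$. So for one of the values $\theta'=H^k\theta$, $0\le k\le W$, none of them lies in $(\theta',H\theta')$. The number $\lambda(D^K\setminus Q)$ is among them and is less than $H\theta'$. Hence it is at most $\theta'$.

If $q\in Q$, then $\mu_{x_i}(q_i)>\theta$. If $a\in P_{x_i}$, then $\mu_{x_i}(a)\ge M\theta>\theta'$, so $q_i=a$ for some $q\in Q$. Thus $\pr_iQ=P_{x_i}$.

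By the choice of $\theta'$, the relation $|\lambda(E)-\lambda(E')|\le\theta'$ is an equivalence on the subsets of $D^K$. Let $\ell(E)$ be the least weight of a set equivalent to $E$. Then $\ell(E)<\ell(E')$ holds exactly if $\lambda(E')-\lambda(E)>\theta'$. In particular $\ell$ is strictly increasing on subsets of $Q$, so the levels $\ell_i(A)=\ell(Q[i,A])$ give a configuration. The cylinder $Q[i,A]$ is equivalent to $\{q\in D^K:q_i\in A\}$, whose weight is $\mu_{x_i}(A)$. Therefore $\ell_i(A)<\ell_i(B)$ holds exactly if $\mu_{x_i}(B)-\mu_{x_i}(A)>\theta'$. As $x_i$ is good, we may replace $\theta'$ by $\theta$ in this condition. So $\ell_i$ and $\ell_{x_i}$ induce the same preorder.
\end{proof}

\begin{claim}\label{cl:snap}
In the configuration from Claim~\ref{cl:conf}, select any pairs of twins whose colors differ by at most $3\sqrt\theta$. The colors can be changed so that they agree on every selected pair and each profile stays in its similarity class.
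\end{claim}

\begin{proof}
A class of the equivalence generated by the selected pairs consists of twins, so it has at most $K$ items. Give all of them the color of one representative. Each color moves by at most $3K\sqrt\theta$, so by~\eqref{eq:far} the order within each profile is preserved.
\end{proof}

\begin{claim}\label{cl:hard}
Step 4 can be carried out in polynomial time.
\end{claim}

\begin{proof}
Let $\bar x$ consist of good variables, put $R=R_{\bar x}$, and take the configuration over $Q\subseteq R$ from Claim~\ref{cl:conf}. Suppose that $(i,A)$ and $(j,B)$ are $R$-bonded by means of $\tilde A$ and $\tilde B$, and write $x=x_i$, $y=x_j$. Since $\lambda_{\bar x}$ is supported in $R$, equation~\eqref{eq:dist} gives $\vc x_{\tilde A}=\vc y_{\tilde B}$. Applying~\eqref{eq:tiny} to $\tilde A\setminus P_x$ and $\tilde B\setminus P_y$ gives $|c_x(A)-c_y(B)|\le2\sqrt\theta$.

By Claim~\ref{cl:snap} we can make the configuration $R$-coherent without changing the output of $h$. So the values assigned to $\bar x$ form a tuple in $R_{\bar x}$. The projection of the set of feasible assignments to the good variables is hard-definable, hence $K$-decomposable. It therefore contains our partial assignment, and Theorem~\ref{thm:nu} provides the extension.
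\end{proof}

\begin{claim}\label{cl:soft}
Every good soft constraint is satisfied.
\end{claim}

\begin{proof}
Let $C$ be good and apply Claim~\ref{cl:conf} to $\bar x(C)$. Since $e_C\le\theta\le\theta'$, all tuples in $Q$ satisfy $C$, and hence so do all tuples in $\gen Q$. Let $(i,A)$ and $(j,B)$ be twins, with $x=x_i$ and $y=x_j$. By~\eqref{eq:dist}, $\norm{\vc x_A-\vc y_B}^2\le\lambda(D^K\setminus Q)<M\theta$. This vector is decided, so $|c_x(A)-c_y(B)|\le\sqrt\theta$. By Claim~\ref{cl:snap} we can make the configuration coherent without changing the output, which therefore lies in $\gen Q$.
\end{proof}

Claims~\ref{cl:good}, \ref{cl:hard} and~\ref{cl:soft} prove the theorem, up to numerical precision. For an exponentially small $\zeta$, the ellipsoid method finds in polynomial time exactly consistent distributions $\lambda_{\bar x}$, with objective at most $\varepsilon+\zeta$, whose matrix of pair probabilities becomes positive semidefinite after adding $\zeta$ times the identity. We use the vectors of this perturbed matrix. The left side of~\eqref{eq:dist} then grows by at most $2|D|\zeta$, for which all the estimates above leave room. The equality $\vc x_{\tilde A}=\vc y_{\tilde B}$ in Claim~\ref{cl:hard} is replaced by $|\vc g\cdot(\vc x_{\tilde A}-\vc y_{\tilde B})|\le\sqrt\theta$. This suffices for Claim~\ref{cl:snap}, and it holds for all the pairs at once except with exponentially small probability. Sampling $\theta$ and $\vc g$ with finite precision adds another exponentially small failure probability. If Step 4 fails, we output an arbitrary feasible assignment. \qed

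\section{The hardness result}\label{sec:hard}

The following theorem completes the proof of Theorem~\ref{thm:main}.

\begin{theorem}\label{thm:ug}
Assume the UGC. If (a) holds and (c) fails, then $\CSP(\Gamma,\Delta)$ has a hard gap.
\end{theorem}

\subsection{Multivalued polymorphisms}

We do not assume that $\Gamma$ contains equality, so soft constraints need not be able to force two variables to agree. For this reason we work with lists of values.

A \emph{multipolymorphism} of arity $n$ is a map $T$ from $D^n$ to nonempty subsets of $D$ such that $T(x_1)\times\dots\times T(x_r)\subseteq S$ whenever $S\in\Gamma$ and the matrix with rows $x_1,\dots,x_r$ has all its columns in $S$. The same property then holds for every $S$ that is pp-definable from $\Gamma$ without equality. We say that $T$ \emph{passes} a test with relation $R$ and rows $x_1,\dots,x_r$ if $T(x_1)\times\dots\times T(x_r)$ \emph{meets} $R$.

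\begin{lemma}\label{lem:multi}
Assume (a). If an $n$-ary multipolymorphism $T$ passes all $n$-ary tests, then $\Gamma$ has an $n$-ary $\Delta$-symmetric polymorphism.
\end{lemma}

\begin{proof}
Let $\Omega$ be the set of pairs $(\sigma,f)$, where $\sigma\in S_n$ and $f:D^n\to D$ satisfies $f(x)\in T(x)$ for all $x$. Every such $f$ is a polymorphism. For $x\in D^n$ define the word $\hat x\in D^\Omega$ by $\hat x(\sigma,f)=f(x\sigma)$, where $x\sigma$ means $x\circ\sigma$. With a sound scheme $h$, the operation $t(x)=h^{(|\Omega|)}(\hat x)$ is a polymorphism of $\Gamma$. We show that it passes every test.

Take a test with relation $R$ and rows $x_1,\dots,x_r$. Let $x_1',\dots,x_r'$ be the rows of the matrix with columns $(a_k,b_k)$, so that $x_i=x_i'\pi_i$ with $\pi_i\in\{\mathrm{id},\pi\}$. Reordering the columns of a test gives a test. So for every $\sigma\in S_n$ there is a tuple $q^\sigma\in R\cap\prod_iT(x_i\sigma)$. If two coordinates agree throughout $R$, then the corresponding rows of the test are equal by~\eqref{eq:rows}, and we may delete one of the coordinates from all these data. Thus we may assume that $R$ is irredundant. By Theorem~\ref{thm:galois}, each box $\prod_iT(x_i'\sigma)$ is then contained in $R$.

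Let $Q\subseteq R$ consist of these boxes and the tuples $q^\sigma$. We define a distribution with support $Q$. Fix $0<\eta<1/|D|$ and choose $\sigma$ uniformly. With probability $\eta$ return $q^\sigma$. Otherwise choose the coordinates independently. The law of the $i$th one is obtained from the uniform distribution on $T(x_i'\sigma)=T(x_i\pi_i^{-1}\sigma)$ by removing mass $\eta$ from the $i$th entry of $q^{\pi_i^{-1}\sigma}$ and renormalizing. The two terms of size $\eta$ cancel after averaging over $\sigma$. So the $i$th marginal is the average of the uniform distributions on the sets $T(x_i\sigma)$, which is the distribution of letters in $\hat x_i$. Consequently the profiles of $\hat x_1,\dots,\hat x_r$ form a configuration over $Q$.

Let $(i,A)$ and $(j,B)$ be twins with $i\ne j$. Since $Q$ contains the boxes, each set $T(x_i\sigma)$ is contained in $A$ or disjoint from it, and likewise for $T(x_j\sigma)$ and $B$. The tuple $q^\sigma$ shows that the same alternative holds for both. So $\hat x_i^{-1}(A)=\hat x_j^{-1}(B)$, and the twins have equal colors. The configuration is coherent, and $(t(x_1),\dots,t(x_r))\in\gen Q\subseteq R$.
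\end{proof}

\subsection{Analytic tools}

We use standard notions for functions on a finite product probability space~\cite{OD14}. Let $\E_j$ average over the $j$th coordinate, let $\partial_j\varphi=\varphi-\E_j\varphi$, and let $\Inf_j(\varphi)=\norm{\partial_j\varphi}_2^2$. The noise operator $\noise_\rho$ keeps each coordinate with probability $\rho$ and resamples it otherwise. We need three facts.

\begin{itemize}
\item[(F1)] If $\varphi$ has values in $[0,1]$ and $\rho<1$, then $\sum_j\Inf_j(\noise_\rho\varphi)\le1/(1-\rho^2)$.
\item[(F2)] For every $n$ and $\rho<1$ there is $p>2$ such that $\norm{\noise_\rho\varphi}_p\le\norm\varphi_2$ for all $L$ and all $\varphi$ on $[n]^L$ with the uniform measure~\cite[Chapter 10]{OD14}.
\item[(F3)] For all $\alpha,\beta>0$ there are $\rho\in(0,1)$ and $\gamma>0$ with the following property. Let $\lambda_1,\dots,\lambda_L$ be distributions on $X\times Y$ whose supports are connected bipartite graphs and whose nonzero probabilities are at least $\alpha$. Let $(y,z)$ have law $\prod_j\lambda_j$. If $\varphi(y),\psi(z)\in[0,1]$ have means at least $\beta$ and all influences of $\noise_\rho\varphi$ and $\noise_\rho\psi$ are at most $\gamma$, then $\E\,\varphi(y)\psi(z)>0$.
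\end{itemize}

Fact (F3) is due to Mossel~\cite{Mo10}. Connectedness bounds the correlation of each $\lambda_j$ by some $\rho_0(\alpha)<1$. For small $\gamma$, his Theorem~1.14 bounds $\E\,\noise_\rho\varphi(y)\noise_\rho\psi(z)$ from below by a positive constant depending only on $\alpha$ and $\beta$. Removing the noise changes the expectation by at most $\max_k\rho_0^k(1-\rho^{2k})$, which is small for $\rho$ close to $1$.

The next lemma removes the assumption on influences. It is in the spirit of the junta theorem of Dinur, Friedgut and Regev~\cite{DFR08}, and the proof uses the regularity argument of~\cite{J16}.

\begin{lemma}\label{lem:junta}
For all finite $X,Y$ and $\alpha,\beta>0$ there is $m_0$ with the following property. Let $\lambda_1,\dots,\lambda_L$ be as in (F3) and let $R\subseteq X\times Y$. Let $F:X^L\to X$ and $F':Y^L\to Y$ satisfy $(F(y),F'(z))\in R$ on the support of $\prod_j\lambda_j$. Then there is $J\subseteq[L]$ with $|J|\le m_0$ such that
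\[
\Pr[(F(y),F'(z))\notin R]\le\beta(1+|X|+|Y|)
\]
whenever the pairs $(y_j,z_j)$ are independent, have the law $\lambda_j$ for $j\in J$, and have the same two marginals as $\lambda_j$ for $j\notin J$.
\end{lemma}

\begin{proof}
Take $\rho$ and $\gamma$ from (F3), and consider the indicators of the events $F(y)=a$ and $F'(z)=b$, for $a\in X$ and $b\in Y$. A \emph{restriction} fixes $(y_j,z_j)_{j\in J}$ and is drawn from $\prod_{j\in J}\lambda_j$. Call it \emph{regular} if all influences of $\noise_\rho\varphi$ are at most $\gamma$ for every restricted indicator $\varphi$. Let $\Phi(J)$ be the expected sum of $\norm{\noise_\rho\varphi}_2^2$ over the restricted indicators. Then $0\le\Phi(J)\le2$.

By the Efron--Stein decomposition, fixing one more coordinate $j$ increases the expectation of $\norm{\noise_\rho\varphi}_2^2$ by $(\rho^{-2}-1)\Inf_j(\noise_\rho\varphi)\ge0$. Start with $J=\emptyset$. As long as the irregular restrictions have probability more than $\beta$, add to $J$ one offending coordinate for each of them. A round adds at most $(|X||Y|)^{|J|}$ coordinates and increases $\Phi$ by at least $\beta\gamma(\rho^{-2}-1)$. So the process stops with $|J|$ bounded independently of $L$.

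Fix a regular restriction. By (F3), if the events $F(y)=a$ and $F'(z)=b$ both have conditional probability at least $\beta$, then $(a,b)\in R$. These probabilities depend only on the marginals outside $J$. The probability that $F(y)$ or $F'(z)$ takes a value of conditional probability less than $\beta$ is at most $\beta(|X|+|Y|)$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:ug}}

A unique game consists of a distribution on the edges $(u,v)$ of a bipartite graph and a permutation $\sigma_{uv}$ of $[L]$ for each edge. A labeling $l$ of the vertices by elements of $[L]$ satisfies the edge if $l(u)=\sigma_{uv}(l(v))$. The UGC states that for every $\varepsilon'>0$ there is $L$ for which it is NP-hard to distinguish games where some labeling satisfies a random edge with probability at least $1-\varepsilon'$ from games where none exceeds $\varepsilon'$.

By Lemma~\ref{lem:multi} there is $n$ such that every $n$-ary multipolymorphism fails some test. There are finitely many of them, so we can fix a finite set $\mathcal T$ of $n$-ary tests such that each fails a test in $\mathcal T$. Let $K$ bound the arities of the relations in $\Gamma$ and in $\mathcal T$. Choose $0<\beta\le1/|D|$ with
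\begin{equation}\label{eq:beta}
|\mathcal T|\,\beta\,(1+2|D|^K+2K|D|)\le1/8 .
\end{equation}
Let $\xi>0$ be an arbitrarily small rational number. The parameters $\gamma$ and then $\varepsilon'\le\xi$ will be chosen small in terms of $\xi$.

\medskip\noindent\textbf{The reduction.}
For $\tau\in\mathcal T$, with the notation of Definition~\ref{def:sym}, and $\omega\in[n]^L$, generate $(y,z)\in X^L\times Y^L$ as follows, independently for each $j\in[L]$. Put $k=\omega_j$, and with probability $\xi$ replace $k$ by a uniform element of $[n]$. Put $(y_j,z_j)=(a_k,b_{\pi(k)})$, and with probability $\xi$ replace this pair by a uniform element of $R$. We view $(y,z)$ as a matrix with $L$ columns and one row for each coordinate of $R$.

A \emph{source} is a way of turning $\omega$ into a random word in $D^L$, together with a \emph{type} in $D^n$. For $\tau\in\mathcal T$ and a coordinate $i$ of its relation, the source $(\tau,i)$ returns the $i$th row of $(y,z)$, and its type is the $i$th row of $\tau$. For every $x\in D^n$ we add a source of type $x$ that returns $x\circ\omega$. Let $\mathcal S$ be the set of sources. Call $(S;s_1,\dots,s_r)$ \emph{admissible} if $S\in\Gamma$ has arity $r$ and the types of the sources $s_1,\dots,s_r$ are the rows of a matrix with columns in $S$. Let $m$ be the number of admissible tuples. Note that $K$, $\beta$, $m$ and $|\mathcal S|$ do not depend on $\xi$.

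The instance has a variable $f_v(x)$ for every right vertex $v$ and every $x\in D^L$. We abbreviate $f_{uv}(x)=f_v(x\circ\sigma_{uv})$. The hard constraints say that each $f_v:D^L\to D$ is a polymorphism of $\Delta$. The soft constraints and their weights are given by the following experiment, which queries independent neighbors as in~\cite{R08}. Choose a left vertex $u$ from the marginal of the edge distribution, a uniform $\omega\in[n]^L$, and a uniform admissible tuple $(S;s_1,\dots,s_r)$. Independently for each $i$, choose a neighbor $v_i$ of $u$ from the conditional distribution and a word $x^i$ from the source $s_i$ applied to $\omega$. Output the constraint
\[
S\bigl(f_{uv_1}(x^1),\dots,f_{uv_r}(x^r)\bigr).
\]
The instance has polynomial size.

\medskip\noindent\textbf{Completeness.}
Given a labeling $l$, the assignment $f_v(x)=x_{l(v)}$ is feasible. It satisfies the chosen soft constraint if $l$ satisfies all the edges $(u,v_i)$ and no replacement occurs in the coordinate $l(u)$. So a labeling of value at least $1-\varepsilon'$ gives loss at most $K(\varepsilon'+2\xi)\le3K\xi$.

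\medskip\noindent\textbf{Soundness.}
Suppose that the game has value at most $\varepsilon'$, and take any feasible assignment. We show that its loss is at least $\beta^K/(2m)$. This bound is independent of $\xi$, so it proves the theorem.

Let $G_{u,s,d}(\omega)$ be the probability that $f_{uv}(x)=d$, where $v$ is a random neighbor of $u$ and $x$ comes from the source $s$ applied to $\omega$. Define
\[
T_{u,\omega}(x)=\{d\in D: G_{u,s,d}(\omega)\ge\beta\text{ for some source $s$ of type $x$}\}.
\]
These sets are nonempty. If $T_{u,\omega}$ passes all tests in $\mathcal T$, then it is not a multipolymorphism. In that case, given $u$ and $\omega$, the soft constraint is violated with probability at least $\beta^K/m$. It therefore suffices to show that $T_{u,\omega}$ passes all tests in $\mathcal T$ with probability at least $1/2$.

Put $\rho=\sqrt{1-\xi}$ and consider a source $s=(\tau,i)$. Let $\psi_{v,s,d}(\omega)$ be the probability that $f_v(x)=d$ when $x$ is generated from $\omega$ with the first kind of replacement omitted. Put $\varphi_{v,s,d}=\noise_\rho\psi_{v,s,d}$, and let $\varphi_{u,s,d}(\omega)$ be the expectation of $\varphi_{v,s,d}(\omega\circ\sigma_{uv})$ over the neighbors $v$ of $u$. Then $G_{u,s,d}=\noise_\rho\varphi_{u,s,d}$. By (F1), each of the functions $\varphi_{v,s,d}$ and $\varphi_{u,s,d}$ has total influence at most $1/\xi$. Call $u$ \emph{flat} if all influences of all the functions $\varphi_{u,s,d}$ are at most $\gamma$.

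\begin{claim}\label{cl:flat}
If $\varepsilon'$ is small enough, then $u$ is flat with probability at least $3/4$.
\end{claim}

\begin{proof}
Label each $u$ that is not flat by some $j$ with $\Inf_j(\varphi_{u,s,d})>\gamma$. By convexity, a random neighbor $v$ satisfies $\Inf_{\sigma_{uv}^{-1}(j)}(\varphi_{v,s,d})\ge\gamma/2$ with probability at least $\gamma/2$. For each $v$, at most $2|\mathcal S||D|/(\xi\gamma)$ coordinates have influence at least $\gamma/2$ on one of its functions. Label $v$ by a random such coordinate, if there is one. If the claim failed, this labeling would have expected value at least $\xi\gamma^2/(16|\mathcal S||D|)$. We choose $\varepsilon'$ below this number.
\end{proof}

\begin{claim}\label{cl:pass}
If $\gamma$ is small enough and $u$ is flat, then $T_{u,\omega}$ passes all tests in $\mathcal T$ with probability at least $3/4$ over $\omega$.
\end{claim}

\begin{proof}
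Fix $\tau\in\mathcal T$. Choose $\omega$, generate $(y,z)$ from it, and independently choose a neighbor $v$ of $u$. The elements $y_j$ and $z_j$ always lie in the same component of $R$. Call this component $w_j$, and put $w=(w_1,\dots,w_L)$.

Let $\lambda$ be the law of the pair that equals $(a_k,b_k)$ for a uniform $k$ with probability $1-\xi$, and is uniform in $R$ otherwise. Its support is $R$, and it has the same marginals as $(y_j,z_j)$. Let $\lambda_j$ be $\lambda$ conditioned on the component $w_j$. It has connected support and nonzero probabilities at least $\xi/|R|$. Its marginals are the laws of $y_j$ and $z_j$ given $w$. Since $f_{uv}\in\Pol(\Delta)$, applying $f_{uv}$ to the rows of $y$ and of $z$ gives maps $F$ and $F'$ as in Lemma~\ref{lem:junta}. The lemma provides a set $J=J(v,w)$ of size at most $m_0$, where $m_0$ does not depend on $L$ or $\gamma$.

We modify $(\omega,z)$ on $J$ to get $(\tilde\omega,\tilde z)$. For $j\in J$, draw $\tilde z_j$ from $\lambda$ conditioned on the first entry being $y_j$. Then draw $\tilde\omega_j$ from the law of $\omega_j$ conditioned on $z_j=\tilde z_j$. Outside $J$ change nothing. Given $v$ and $w$, the pair $(y,\tilde z)$ is of the kind considered in Lemma~\ref{lem:junta}, and $(\tilde\omega,\tilde z)$ has the same law as $(\omega,z)$. In particular, $(v,\tilde\omega,\tilde z)$ has the same law as $(v,\omega,z)$.

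Let $q=(F(y),F'(\tilde z))$. By Lemma~\ref{lem:junta}, $q\in R$ except with probability $\beta(1+2|D|^K)$. For a coordinate $i$ in the first group, $G_{u,(\tau,i),d}(\omega)$ is the probability that $q_i=d$ given $\omega$. Hence $G_{u,(\tau,i),q_i}(\omega)\ge2\beta$ except with probability $2\beta|D|$. For $i$ in the second group the same holds with $\tilde\omega$ in place of $\omega$.

It remains to compare $G(\omega)$ with $G(\tilde\omega)$, where $G=G_{u,(\tau,i),d}$. Given $v$ and $w$, the words $\omega$ and $\tilde\omega$ have the same product law and agree outside $J$. Let $\bar G$ be the average of $G$ over the coordinates in $J$ under this law. Then $\bar G(\omega)=\bar G(\tilde\omega)$, and by the Efron--Stein inequality
\[
\E\bigl[(G(\omega)-G(\tilde\omega))^2\mid v,w\bigr]\le4\,\E\bigl[(G-\bar G)^2\mid v,w\bigr]\le4\sum_{j\in J}\E\bigl[(\partial_jG)^2\mid w\bigr].
\]
Here $\partial_j$ refers to the uniform measure on $[n]^L$. We may use it because $\E_jG$ does not depend on $\omega_j$, and the variance in a coordinate is at most the mean square distance from any such function. Take $p$ from (F2) and write $\varphi=\varphi_{u,(\tau,i),d}$. By Jensen's inequality, (F2) and flatness,
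\[
\E\max_j\E\bigl[(\partial_jG)^2\mid w\bigr]\le\Bigl(\sum_j\norm{\partial_jG}_p^p\Bigr)^{2/p}\le\Bigl(\sum_j\Inf_j(\varphi)^{p/2}\Bigr)^{2/p}\le\bigl(\gamma^{p/2-1}/\xi\bigr)^{2/p}.
\]
So $\E(G(\omega)-G(\tilde\omega))^2\le4m_0(\gamma^{p/2-1}/\xi)^{2/p}$. We choose $\gamma$ so small that the events $|G(\omega)-G(\tilde\omega)|>\beta$, over all $\tau$, $i$ and $d$, have total probability at most $1/8$.

Outside the exceptional events listed above, $q$ lies in $R$ and $G_{u,(\tau,i),q_i}(\omega)\ge\beta$ for every $i$. So $T_{u,\omega}$ passes $\tau$. By~\eqref{eq:beta} and the choice of $\gamma$, the exceptional events of all the tests have total probability at most $1/4$.
\end{proof}

By Claims~\ref{cl:flat} and~\ref{cl:pass}, $T_{u,\omega}$ passes all tests in $\mathcal T$ with probability at least $9/16$. This proves Theorem~\ref{thm:ug}. \qed

\subsection{Final remarks}

Theorem~\ref{thm:main} says when a robust algorithm exists and gives the best error that holds for all tractable pairs. It does not determine the optimal error function of an individual pair, and we leave this open even for $\Delta=\emptyset$.

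The theorem also does not cover hard relations that cannot be imposed softly. There the answer is different: the hard constraints may be linear equations, as long as the soft constraints do not interact with them. A classification of all pairs of languages would contain the dichotomy theorem for the decision CSP. Can it be derived from that theorem and Theorem~\ref{thm:main}?

\begin{thebibliography}{99}\small

\bibitem{BP75} K.~A. Baker and A.~F. Pixley. Polynomial interpolation and the Chinese remainder theorem for algebraic systems. \emph{Math. Z.} 143, 1975.

\bibitem{BanK09} N.~Bansal and S.~Khot. Optimal long code test with one free bit. In \emph{FOCS}, 2009.

\bibitem{B13} L.~Barto. Finitely related algebras in congruence distributive varieties have near unanimity terms. \emph{Canad. J. Math.} 65, 2013.

\bibitem{BK14} L.~Barto and M.~Kozik. Constraint satisfaction problems solvable by local consistency methods. \emph{J. ACM} 61, 2014.

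\bibitem{BK16} L.~Barto and M.~Kozik. Robustly solvable constraint satisfaction problems. \emph{SIAM J. Comput.} 45, 2016. arXiv:1512.01157.

\bibitem{BEM26} N.~Benedetto Proen\c{c}a, K.~I. Encz, and M.~Mastrolilli. Robust approximation and the arity barrier at width two. arXiv:2609.37417, 2026.

\bibitem{BKKR69} V.~G. Bodnarchuk, L.~A. Kaluzhnin, V.~N. Kotov, and B.~A. Romov. Galois theory for Post algebras I, II. \emph{Cybernetics} 5, 1969.

\bibitem{Br22} Z.~Brady. Notes on CSPs and polymorphisms. arXiv:2210.07383, 2022.

\bibitem{BCGPZ26} J.~Brakensiek, L.~Ciardo, V.~Guruswami, A.~Potechin, and S.~\v{Z}ivn\'y. New algorithms and hardness results for robust satisfiability of (promise) CSPs. arXiv:2602.10368, 2026.

\bibitem{BGS23} J.~Brakensiek, V.~Guruswami, and S.~Sandeep. SDPs and robust satisfiability of promise CSP. In \emph{STOC}, 2023.

\bibitem{DKKMMO} V.~Dalmau, M.~Kozik, A.~Krokhin, K.~Makarychev, Y.~Makarychev, and J.~Opr\v{s}al. Robust algorithms with polynomial loss for near-unanimity CSPs. \emph{SIAM J. Comput.} 48, 2019.

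\bibitem{DK13} V.~Dalmau and A.~Krokhin. Robust satisfiability for CSPs: hardness and algorithmic results. \emph{ACM Trans. Comput. Theory} 5, 2013.

\bibitem{DKM18} V.~Dalmau, A.~Krokhin, and R.~Manokaran. Towards a characterization of constant-factor approximable finite-valued CSPs. \emph{J. Comput. System Sci.} 97, 2018.

\bibitem{DHL25} I.~DeHaan, N.~Huang, and E.~Lee. On the constant-factor approximability of minimum cost constraint satisfaction problems. In \emph{APPROX}, 2025. arXiv:2507.08693.

\bibitem{DFR08} I.~Dinur, E.~Friedgut, and O.~Regev. Independent sets in graph powers are almost contained in juntas. \emph{Geom. Funct. Anal.} 18, 2008.

\bibitem{DGKR05} I.~Dinur, V.~Guruswami, S.~Khot, and O.~Regev. A new multilayered PCP and the hardness of hypergraph vertex cover. \emph{SIAM J. Comput.} 34, 2005.

\bibitem{G68} D.~Geiger. Closed systems of functions and predicates. \emph{Pacific J. Math.} 27, 1968.

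\bibitem{GL16} V.~Guruswami and E.~Lee. Complexity of approximating CSP with balance/hard constraints. \emph{Theory Comput. Syst.} 59, 2016.

\bibitem{GZ12} V.~Guruswami and Y.~Zhou. Tight bounds on the approximability of almost-satisfiable Horn SAT and exact hitting set. \emph{Theory Comput.} 8, 2012.

\bibitem{H01} J.~H\aa stad. Some optimal inapproximability results. \emph{J. ACM} 48, 2001.

\bibitem{JCC98} P.~Jeavons, D.~Cohen, and M.~C. Cooper. Constraints, consistency and closure. \emph{Artificial Intelligence} 101, 1998.

\bibitem{J16} C.~Jones. A noisy-influence regularity lemma for Boolean functions. arXiv:1610.06950, 2016.

\bibitem{JMMM16} J.~Jovanovi\'c, P.~Markovi\'c, R.~McKenzie, and M.~Moore. Optimal strong Mal'cev conditions for congruence meet-semidistributivity in locally finite varieties. \emph{Algebra Universalis} 76, 2016.

\bibitem{K02} S.~Khot. On the power of unique 2-prover 1-round games. In \emph{STOC}, 2002.

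\bibitem{KZ26} M.~Kozik and S.~\v{Z}ivn\'y. Constant-factor approximation of MinCostCSP with a conservative majority polymorphism. arXiv:2607.10667, 2026.

\bibitem{KOTYZ} G.~Kun, R.~O'Donnell, S.~Tamaki, Y.~Yoshida, and Y.~Zhou. Linear programming, width-1 CSPs, and robust satisfaction. In \emph{ITCS}, 2012.

\bibitem{Mi78} A.~Mitschke. Near unanimity identities and congruence distributivity in equational classes. \emph{Algebra Universalis} 8, 1978.

\bibitem{Mo10} E.~Mossel. Gaussian bounds for noise correlation of functions. \emph{Geom. Funct. Anal.} 19, 2010. arXiv:math/0703683.

\bibitem{OD14} R.~O'Donnell. \emph{Analysis of Boolean Functions}. Cambridge University Press, 2014.

\bibitem{OAI26} OpenAI. The Unique Games Theorem. Preprint, September 2026, \texttt{github.com/openai/math}.

\bibitem{R08} P.~Raghavendra. Optimal algorithms and inapproximability results for every CSP? In \emph{STOC}, 2008.

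\bibitem{Z98} U.~Zwick. Finding almost-satisfying assignments. In \emph{STOC}, 1998.

\end{thebibliography}
\end{document}
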